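\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{sublemma}[lemma]{Sublemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}

\newcommand{\ve}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tS}{\widetilde{S}}

\begin{document}
\title{Quasi-Stability along Center Leaves\\ and a Counterexample to Plaque Expansivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
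Hu and Zhu proved that a partially hyperbolic diffeomorphism with $C^1$ center foliation is topologically and structurally stable up to motions along center leaves. We show that the topological statement holds for every plaque expansive center foliation, and that for dynamically coherent diffeomorphisms it is equivalent to plaque expansivity. This hypothesis cannot be removed. For every $c\ge2$ we construct a volume preserving, dynamically coherent, $C^\infty$ partially hyperbolic diffeomorphism with $c$-dimensional center which is not plaque expansive. It is a $C^\infty$ limit of diffeomorphisms whose center bundles are, $C^1$ robustly, not tangent to any foliation. Thus the plaque expansivity conjecture is false, center foliations need not be structurally stable, and dynamical coherence is not an open property.
\end{abstract}

\section{Introduction}

This paper asks what must be assumed about the center foliation of a partially hyperbolic diffeomorphism for the diffeomorphism to be stable up to motions along center leaves.

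Partial hyperbolicity goes back to Brin and Pesin \cite{BP}, and the stability theory of normally hyperbolic foliations to Hirsch, Pugh and Shub \cite{HPS}. Accounts of the subject are given in \cite{Pesin} and \cite{RHU}.

An Anosov diffeomorphism $f$ is conjugate to its $C^1$ perturbations, and it is a factor of its $C^0$ perturbations \cite{Walters}. Hu and Zhu \cite{HZ} extended both facts to partially hyperbolic diffeomorphisms. They replace the equation $\pi\circ g=f\circ\pi$ by one in which the two sides differ by a small motion in the center direction, and they call the resulting properties structural and topological \emph{quasi-stability}. If the motions are only translations by center vectors in exponential charts, the topological statement needs no hypothesis. To make the motions follow center leaves, and to obtain a homeomorphism $\pi$ for $C^1$ perturbations, they assume that the center foliation is $C^1$ \cite[Theorems B and C]{HZ}.

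The natural weaker hypothesis is \emph{plaque expansivity}. Every $C^1$ center foliation is plaque expansive, and a plaque expansive center foliation persists under $C^1$ perturbation up to leaf conjugacy \cite[\S7]{HPS}. Whether every center foliation is plaque expansive has been a question since \cite{HPS}; see \cite[Problem 46]{RHU} and \cite{PSW}. The affirmative answer is known as the plaque expansivity conjecture. It has been proved for neutral centers \cite{RHU}, quasi-isometric strong foliations \cite{Ham}, uniformly compact center foliations \cite{BB,Carrasco} and discretized Anosov flows \cite{Mar}. The related question of whether dynamical coherence is $C^1$ open is recorded in \cite{LP,PS}.

In Theorem A we prove topological quasi-stability along center leaves for every plaque expansive center foliation, and we prove the converse for dynamically coherent diffeomorphisms. In Theorem B we disprove the conjecture in every center dimension $c\ge2$. In Theorem C we show that the same examples are neither topologically nor structurally quasi-stable along center leaves, and that arbitrarily small perturbations of them have no center foliation at all. We do not decide the conjecture for one-dimensional centers.

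The example with $c=2$ is the time one map of the fiberwise geodesic flow on a bundle of hyperbolic surfaces over the circle. Suppose that two geodesics travel together for a long distance before they separate. Each iterate uses up one unit of this distance. A pseudo orbit, however, can also drift slowly around the base circle, and the monodromy then stretches the remaining distance exponentially. So the pseudo orbit never reaches the place where the geodesics separate.

The closest earlier result to Theorem A is due to Li, Morales and Shin \cite{LMS}. They obtain a set-valued semiconjugacy when $f$ is plaque expansive and $E^{cs}$, $E^{cu}$ are uniquely integrable. Our proof of the direct implication combines the fixed point method of Kryzhevich and Tikhomirov \cite{KT} with the scheme of Walters \cite{Walters1}, and the main new point in Theorem A is the converse. A proof of the conjecture for dynamically coherent systems was announced in \cite{Kr} and used in \cite[Theorem B]{HZZ} to drop the $C^1$ hypothesis of \cite{HZ}. Later work such as \cite{LMS} treats the problem as open, and Theorems B and C show that those two statements do not hold in that generality.

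The closest earlier work to Theorems B and C is that of Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}. They construct robustly incoherent diffeomorphisms on unit tangent bundles of surfaces, in pseudo-Anosov classes. A variant that they attribute to Flaminio composes geodesic flows along a path of hyperbolic metrics. We make the parameter of such a path into a center coordinate, and we borrow from \cite{BGHP} the shadowing of center curves by geodesics. Fiberwise geodesic flows are studied in \cite{FG}. The description of unit vectors by ideal triples is classical (see \cite{Gromov}), and their use to produce sections of bounded speed is as in Mosher \cite{Mosher}.

Section \ref{SDef} contains the definitions and the statements. Theorem A is proved in Section \ref{STop}. The example is constructed in Section \ref{SEx}, where Theorem B is proved, and its perturbations are treated in Section \ref{SPert}. The last two sections do not depend on Section \ref{STop}.

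\section{Definitions, statement of results and notation}\label{SDef}

Let $M$ be a closed connected Riemannian manifold. A diffeomorphism $f\in\Diff^1(M)$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and constants $C\ge1$, $0<\lambda<\nu<1$ such that for all $n\ge0$,
$$
\|Df^n|_{E^s}\|\le C\lambda^n,\qquad \|Df^{-n}|_{E^u}\|\le C\lambda^n,\qquad \|Df^{\pm n}|_{E^c}\|\le C\nu^{-n}.
$$
A \emph{foliation tangent to} a continuous bundle $E$ is a $C^0$ foliation whose leaves are $C^1$ and tangent to $E$. The bundles $E^s$ and $E^u$ are tangent to invariant foliations $\W^s$ and $\W^u$. A \emph{center foliation} $\W^c$ is an invariant foliation tangent to $E^c$. We call $f$ \emph{dynamically coherent} if $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations $\W^{cs}$ and $\W^{cu}$. In that case $\W^c$ denotes their intersection.

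For a foliation $\W$, let $\W_\ve(x)$ be the closed $\ve$-ball about $x$ in its leaf. In exponential coordinates at $x$ the local leaves near $x$ are graphs. They vary continuously, and their slopes tend to zero uniformly as the neighborhood shrinks. We fix $\rho>0$ so small that this description applies at scale $\rho$ to the foliations above. In particular,
\begin{equation}\label{eplaque}
y\in\W_\rho(x)\quad\Longrightarrow\quad y\in\W_{2d(x,y)}(x).
\end{equation}

Put $H_x=E^s_x\oplus E^u_x$, with the norm $|v|=\max\{\|v^s\|,\|v^u\|\}$, and let $H_x(\ve)$ be its closed $\ve$-ball. For $y$ close to $x$, the plaque $\W^c_\rho(y)$ meets $\exp_xH_x(\rho)$ in exactly one point $\tau_x(y)$. This is the motion called $\tau^{(2)}_x$ in \cite{HZ}. It is continuous in $(x,y)$, it moves $y$ a leafwise distance $O(d(x,y))$, and
\begin{equation}\label{etau}
\exp_x^{-1}\tau_x(y)=(\Pi^s_x+\Pi^u_x)\exp_x^{-1}y+o(d(x,y)),
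\end{equation}
where $\Pi^s_x,\Pi^u_x$ are the projections given by the splitting.

\begin{definition}
A \emph{center $\ve$-pseudo orbit} is a sequence $(x_n)_{n\in\Z}$ with $x_{n+1}\in\W^c_\ve(f(x_n))$ for all $n$. We call $f$ \emph{plaque expansive} if there is $\ve>0$ such that any two center $\ve$-pseudo orbits with $d(x_n,y_n)\le\ve$ for all $n$ satisfy $y_0\in\W^c_\rho(x_0)$.
\end{definition}

\begin{definition}\label{Dqs}
We call $f$ \emph{topologically quasi-stable along $\W^c$} if for every $\ve>0$ there is $\delta>0$ such that every homeomorphism $g$ with $d(f,g)<\delta$ admits a continuous map $\pi:M\to M$ with
\begin{equation}\label{eqs}
d(\pi,\id_M)<\ve,\qquad \pi(g(x))\in\W^c_\ve\bigl(f(\pi(x))\bigr)\quad\text{for all }x\in M.
\end{equation}
\end{definition}

\begin{ThmA}
Let $f$ be a partially hyperbolic diffeomorphism with a center foliation $\W^c$.
\begin{enumerate}
\item[{\rm(1)}] If $f$ is plaque expansive, then it is topologically quasi-stable along $\W^c$. More precisely, for every small $\ve>0$ there is $\delta>0$ such that for each homeomorphism $g$ with $d(f,g)<\delta$, exactly one map $\pi:M\to M$ satisfies
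\begin{equation}\label{eThmA}
\pi(x)\in\exp_xH_x(\ve),\qquad \pi\circ g(x)=\tau_{g(x)}\circ f\circ\pi(x)\quad\text{for all }x\in M.
\end{equation}
This map is continuous and surjective.
\item[{\rm(2)}] If $f$ is dynamically coherent and topologically quasi-stable along $\W^c$, then it is plaque expansive.
\end{enumerate}
\end{ThmA}

Part (1) does not require dynamical coherence. It applies whenever $E^c$ is Lipschitz, by Proposition \ref{PLip}. The next theorem shows that no H\"older condition can take the place of the Lipschitz condition.

\begin{ThmB}
For every $c\ge2$ there are a closed manifold $M$ of dimension $c+2$ and a volume preserving partially hyperbolic $f\in\Diff^\infty(M)$ with $\dim E^c=c$ such that:
\begin{enumerate}
\item[{\rm(1)}] $\|Df^n|_{E^c}\|\le C(1+|n|)$ for all $n\in\Z$, and $E^c$ has modulus of continuity $Ct(1+|\log t|)$;
\item[{\rm(2)}] $f$ is dynamically coherent, and every $C^1$ curve tangent to $E^c$, $E^{cs}$ or $E^{cu}$ lies in a leaf of the corresponding foliation;
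\item[{\rm(3)}] $f$ is not plaque expansive.
\end{enumerate}
\end{ThmB}

By Theorem A, such an $f$ is not topologically quasi-stable along $\W^c$. This leaves open what happens under $C^1$ perturbation, since plaque expansivity is only known to be sufficient for structural stability.

\begin{ThmC}
Let $f$ be one of the diffeomorphisms constructed for Theorem B. There are $\ve>0$ and a $C^1$ open set $\mathcal V$ of partially hyperbolic diffeomorphisms such that for every $g\in\mathcal V$:
\begin{enumerate}
\item[{\rm(1)}] no continuous map $\pi$ satisfies \eqref{eqs};
\item[{\rm(2)}] no foliation, invariant or not, is tangent to $E^c_g$.
\end{enumerate}
Moreover, $f$ is a $C^\infty$ limit of volume preserving $C^\infty$ elements of $\mathcal V$.
\end{ThmC}

Hence Theorems B and C of \cite{HZ} both become false if the $C^1$ hypothesis is replaced by dynamical coherence. Also, neither dynamical coherence nor the existence of a center foliation is an open property in the $C^r$ topology, for any $1\le r\le\infty$.

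\begin{remark}
For $c=2$ the manifold has dimension four, the least possible when $\dim E^c\ge2$. The examples preserve each fiber of a fibration, so they are not transitive.
\end{remark}

Throughout, $C$ denotes a positive constant which may change from line to line, and estimates written with $O(\cdot)$ or $o(\cdot)$ are uniform over $M$. Bundles and foliations without a subscript naming a map are those of $f$.

\section{Topological quasi-stability}\label{STop}

In this section we use an adapted metric, so that $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$ are at most $\lambda<1$. As in \cite{HZ}, \eqref{eThmA} refers to such a metric. The two definitions above do not depend on the metric.

\subsection{Sufficiency of plaque expansivity}

For $x'$ close to $f(x)$ and small $v\in H_x$, put
$$
T_{x,x'}(v)=\exp_{x'}^{-1}\circ\,\tau_{x'}\circ f\circ\exp_x(v)\in H_{x'}.
$$

\begin{proof}[Proof of Theorem A(1)]
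Let $\ve$ be small, take $\delta$ from Lemma \ref{Lshadow} below, and let $d(f,g)<\delta$. For $x\in M$ put $x_n=g^n(x)$ and consider the equations
\begin{equation}\label{erec}
v_{n+1}=T_{x_n,x_{n+1}}(v_n),\qquad v_n\in H_{x_n}(\ve),\qquad n\in\Z.
\end{equation}
By the lemma they have a solution. Two solutions $(v_n)$, $(v_n')$ give center $C\ve$-pseudo orbits $y_n=\exp_{x_n}v_n$ and $y_n'=\exp_{x_n}v_n'$ with $d(y_n,y_n')\le4\ve$. Plaque expansivity gives $y_n'\in\W^c_\rho(y_n)$ for every $n$. Both points lie on $\exp_{x_n}H_{x_n}(\rho)$, so they coincide. Thus the solution is unique.

Define $\pi(x)=\exp_xv_0$. Uniqueness gives $\pi(g(x))=\exp_{g(x)}v_1$, so \eqref{eThmA} holds. Conversely, any map satisfying \eqref{eThmA} yields a solution of \eqref{erec}, and hence equals $\pi$. A termwise limit of solutions is a solution, so a diagonal argument shows that $\pi$ has closed graph. Therefore $\pi$ is continuous. It is homotopic to the identity, so it has nonzero degree mod $2$ and is surjective. Finally, \eqref{eThmA} implies \eqref{eqs} with $C\ve$ in place of $\ve$.
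\end{proof}

\begin{lemma}\label{Lshadow}
For every small $\ve>0$ there is $\delta\in(0,\ve)$ such that \eqref{erec} has a solution whenever $d(f(x_n),x_{n+1})<\delta$ for all $n$.
\end{lemma}

\begin{proof}
Fix $\lambda_1\in(\lambda,1)$. Let $J_n$ be parallel transport from $f(x_n)$ to $x_{n+1}$, and put
$$
A_n=A_n^s\oplus A_n^u,\qquad A^i_n=\Pi^i_{x_{n+1}}\circ J_n\circ Df|_{E^i_{x_n}}\quad(i=s,u).
$$
For small $\delta$ we have $\|A^s_n\|\le\lambda_1$ and $\|(A_n^u)^{-1}\|\le\lambda_1$. By \eqref{etau} and the uniform continuity of $Df$ and of the splitting, the remainder $R_n=T_{x_n,x_{n+1}}-A_n$ satisfies $|R_n|\le C\delta+o(\ve)$ on $H_{x_n}(\ve)$. Taking first $\ve$ and then $\delta$ small, we get $|R_n|\le(1-\lambda_1)\ve$ there. The formulas
$$
w^s_{n+1}=A^s_nv^s_n+R^s_n(v_n),\qquad w^u_n=(A^u_n)^{-1}\bigl(v^u_{n+1}-R^u_n(v_n)\bigr)
$$
therefore define a self-map $(v_n)\mapsto(w_n)$ of $\prod_nH_{x_n}(\ve)$. In the product topology this set is compact and convex and the map is continuous. The Schauder--Tychonoff theorem gives a fixed point, which solves \eqref{erec}.
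\end{proof}

The following is essentially the argument of \cite{HPS} for $C^1$ foliations. We include it for comparison with Theorem B(1).

\begin{proposition}\label{PLip}
If $f$ has a center foliation and $E^c$ is Lipschitz, then $f$ is plaque expansive.
\end{proposition}

\begin{proof}
Let $(x_n)$, $(y_n)$ be center $\ve$-pseudo orbits with $d(x_n,y_n)\le\ve$, and put $v_n=\exp_{x_n}^{-1}\tau_{x_n}(y_n)$. Work in exponential coordinates at $x_{n+1}$, split as $E^c\oplus H$. The plaques through $f(x_n)=(a,\chi_0(a))$ and $f(\exp_{x_n}v_n)=(a',\chi(a'))$ are graphs of maps with $\chi_0(0)=0$ and $\chi(0)=v_{n+1}$. As $\ve\to0$, the two points differ by $J_nDf\,v_n+o(1)|v_n|$, and $\chi_0$ has slope $o(1)$. Hence $\chi(a')-\chi_0(a')=A_nv_n+o(1)|v_n|$.

Along the segment from $a'$ to $0$, which has length $O(\ve)$, the maps $\chi$ and $\chi_0$ solve the same Lipschitz differential equation. Gronwall's inequality gives $v_{n+1}=A_nv_n+o(1)|v_n|$. It follows that $\sup_n|v_n|\le(\lambda_1+o(1))\sup_n|v_n|$. So $v_0=0$ if $\ve$ is small.
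\end{proof}

\subsection{Necessity of plaque expansivity}

\begin{proof}[Proof of Theorem A(2)]
Take $\ve_0$ from Lemma \ref{Ljumps} below and put $\ve=\ve_0/3$. Choose a small $\delta<\ve$ such that Definition \ref{Dqs} holds for $\ve$ with $6\delta$ in place of $\delta$. Choose $\beta\in(0,\delta/2)$ such that $d(a,x)\le2\beta$, $d(b,x')\le2\beta$ and $d(f(x),x')\le\beta$ imply $d(f(a),b)<\delta$. Let $\mathcal A\subset M$ be finite and $\beta$-dense, and let $\sigma$ be the shift on
\begin{equation}\label{eshift}
\mathcal X=\{\mathbf a\in\mathcal A^{\Z}:\ d(f(a_n),a_{n+1})<\delta\text{ for all }n\}.
\end{equation}
Take $g$ and $\iota:\mathcal X\to M$ from Lemma \ref{Lhorse} below, and a continuous $\pi$ satisfying \eqref{eqs} for this $g$.

Let $(x_n)$, $(y_n)$ be center $\beta$-pseudo orbits with $d(x_n,y_n)\le\beta$. Pick $a_n\in\mathcal A$ within $\beta$ of $x_n$, and so within $2\beta$ of $y_n$. Then $\mathbf a\in\mathcal X$. For $N\ge1$, let $(x^N_n)$ agree with $(x_n)$ for $|n|\le N$ and continue as a true orbit of $f$ in both directions. Choose $\mathbf a^N\in\mathcal X$ which agrees with $\mathbf a$ for $|n|\le N$ and has $d(a^N_n,x^N_n)\le2\beta$ for all $n$.

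The sequence $\pi(g^n(\iota\,\mathbf a^N))$ is a center $\ve$-pseudo orbit, and its $n$th term is within $\ve+\delta+2\beta\le\ve_0$ of $x_n^N$. By Lemma \ref{Ljumps}, $\pi(\iota\,\mathbf a^N)$ lies in the compact set $\W^c_{2\ve_0}(x_0)$. Since $\mathbf a^N\to\mathbf a$, so does $\pi(\iota\,\mathbf a)$. The same argument applies to $(y_n)$ with the same $\mathbf a$, and gives $\pi(\iota\,\mathbf a)\in\W^c_{2\ve_0}(y_0)$. Hence $y_0\in\W^c_\rho(x_0)$.
\end{proof}

\begin{lemma}\label{Ljumps}
Let $f$ be dynamically coherent. There is $\ve_0\in(0,\rho/4)$ with the following property. If $(x_n)$, $(y_n)$ are center $\ve_0$-pseudo orbits, $d(x_n,y_n)\le\ve_0$ for all $n$, and $x_{n+1}=f(x_n)$ for all but finitely many $n$, then $y_0\in\W^c_{2\ve_0}(x_0)$.
\end{lemma}

\begin{proof}
Let $w_n$ be the unique point of $\W^u_\rho(x_n)\cap\W^{cs}_\rho(y_n)$. Its leafwise distances to $x_n$ and $y_n$ are $O(\ve_0)$. Take $N\ge0$ such that $x_{n+1}=f(x_n)$ for $n\ge N$. Since center plaques lie in center-stable plaques, $w_{n+1}=f(w_n)$ for $n\ge N$. Expansion along $\W^u$ forces $w_N=x_N$, so $y_N\in\W^{cs}_\rho(x_N)$.

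If $y_{n+1}\in\W^{cs}_\rho(x_{n+1})$, then \eqref{eplaque} gives $f(y_n)\in\W^{cs}_{4\ve_0}(f(x_n))$, and hence $y_n\in\W^{cs}_\rho(x_n)$. By induction and \eqref{eplaque}, $y_0\in\W^{cs}_{2\ve_0}(x_0)$. Reversing time gives $y_0\in\W^{cu}_{2\ve_0}(x_0)$. The intersection of these two plaques is contained in $\W^c_\rho(x_0)$, and \eqref{eplaque} finishes the proof.
\end{proof}

\begin{lemma}\label{Lhorse}
Let $\delta>0$ be small, let $\mathcal A\subset M$ be finite, and define $\mathcal X$ by \eqref{eshift}. There are a homeomorphism $g$ with $d(f,g)<6\delta$ and a continuous map $\iota:\mathcal X\to M$ such that $g\circ\iota=\iota\circ\sigma$ and $d(\iota\,\mathbf a,a_0)<\delta$.
\end{lemma}

\begin{proof}
Let $m=\dim M\ge3$. Choose disjoint coordinate cubes $R_a\cong[0,1]^m$ with $a\in R_a$, for $a\in\mathcal A$, such that $R_a$ and $f(R_a)$ have diameter less than $\delta$. For each pair $(a,b)$ with $d(f(a),b)<\delta$, choose boxes
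$$
P_{ab}=I_{ab}\times[0,1]^{m-1}\subset R_a,\qquad P'_{ab}=[0,1]\times D_{ab}\subset R_b .
$$
Here $I_{ab}$ is an interval and $D_{ab}$ is a cube, both of side at most $1/2$. We take the $P_{ab}$ pairwise disjoint, and likewise the $P_{ab}'$. Let $\phi_{ab}:P_{ab}\to P'_{ab}$ be a diagonal affine bijection. Both $f(P_{ab})$ and $P'_{ab}$ lie in the ball $B(b,2\delta)$. Reversing the first coordinate if necessary, we arrange that $\phi_{ab}\circ f^{-1}$ preserves the orientation of this ball.

We now extend the maps $\phi_{ab}$ to a homeomorphism. Choose interior points $o_{ab}\in P_{ab}$ such that the sets $\{f(o_{ab}),\phi_{ab}(o_{ab})\}$ are pairwise disjoint. Since $m\ge3$, the two points of each set can be joined inside $B(b,2\delta)$ by arcs which are pairwise disjoint. By the disc theorem there is a homeomorphism $h$, supported in disjoint thin neighborhoods of the arcs, with $h\circ f=\phi_{ab}$ near $o_{ab}$.

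Fix a small $t>0$. Let $k$ be a homeomorphism, supported in disjoint small neighborhoods of the sets $f(P_{ab})$, such that $f^{-1}kf$ acts on $P_{ab}$ as the homothety of ratio $t$ about $o_{ab}$. Let $k'$ be a homeomorphism, supported in disjoint small neighborhoods of the sets $P'_{ab}$, which acts on $P'_{ab}$ as the homothety of ratio $t$ about $\phi_{ab}(o_{ab})$. Then $g=(k')^{-1}\circ h\circ k\circ f$ equals $\phi_{ab}$ on $P_{ab}$, and $d(f,g)<\delta+4\delta+\delta$.

For $\mathbf a\in\mathcal X$, the set $\bigcap_{|n|\le N}g^{-n}(P_{a_na_{n+1}})$ is a nonempty box in $R_{a_0}$ with sides at most $2^{-N}$. Define $\iota\,\mathbf a$ to be the common point of these boxes. This map has the required properties.
\end{proof}

\section{Failure of plaque expansivity}\label{SEx}

We use two standard facts about the hyperbolic plane; see \cite[Chapter III.H]{BH} and \cite[Chapter 3]{CDP}.
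\begin{enumerate}
\item[(Q1)] A quasi-geodesic $\R\to\HH^2$ has two distinct ideal endpoints, and its Hausdorff distance from the geodesic joining them is bounded in terms of its constants. Consequently, if quasi-geodesics with common constants converge uniformly on compact sets, then their endpoints converge to those of the limit.
\item[(Q2)] There is $T>0$ such that the curves $\R\to\HH^2$ which, on each time interval of length $T$, stay within distance $1$ of some unit speed geodesic parametrized by that interval are quasi-geodesics with common constants.
\end{enumerate}

\subsection{The construction}

Let $S$ be a closed oriented surface of genus two, with universal cover $\tS$. Choose an orientation preserving diffeomorphism $\psi$ of $S$ whose action on $H^1(S;\R)$ has an eigenvalue $\Lambda>1$. For instance, a product of opposite Dehn twists about two curves meeting once has the eigenvalue $(3+\sqrt5)/2$. There are then a closed, non-exact $1$-form $\omega$ and a function $q$ with
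\begin{equation}\label{eomega}
\psi^*\omega=\Lambda\omega+dq .
\end{equation}

Choose a smooth family $(m_\theta)_{\theta\in\R}$ of metrics of curvature $-1$ on $S$ with $m_{\theta+1}=\psi^*m_\theta$. To obtain one, take any smooth family of metrics with this equivariance, and replace each by the unique hyperbolic metric conformal to it. The result is smooth in $\theta$ by the implicit function theorem, since the curvature equation has the invertible linearization $\Delta-2$. Put
$$
\hM=\{(v,\theta,z)\in T\tS\times\R\times\R^{c-2}:\ \|v\|_{m_\theta}=1\},\qquad p=(\theta,z):\hM\to\R^{c-1}.
$$
The coordinate $z$ is absent when $c=2$. The \emph{base point} of $(v,\theta,z)$ is the point of $\tS$ at which $v$ is attached. Let $G$ be the group generated by $\pi_1(S)$, the integer translations of $z$, and the map $(v,\theta,z)\mapsto(D\widetilde\psi\,v,\theta-1,z)$, where $\widetilde\psi$ is a lift of $\psi$. Then $M=\hM/G$ is a closed manifold of dimension $c+2$.

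Each fiber of $p$ is the unit tangent bundle of an oriented hyperbolic plane. The geodesic flows and the unstable and stable horocycle flows of the fibers define smooth flows $\varphi^t$, $h^+_a$, $h^-_a$ on $\hM$. They commute with $G$, so they descend to $M$, and they satisfy
\begin{equation}\label{ecomm}
\varphi^t\circ h^\pm_a=h^\pm_{ae^{\pm t}}\circ\varphi^t .
\end{equation}
Let $X$, $Y^+$, $Y^-$ be their generators. Our diffeomorphism is
$$
f=\varphi^1:M\to M .
$$
It preserves the volume given by the Liouville measures of the fibers and $d\theta\,dz$. We fix a smooth metric on $M$ with $\|Y^+\|=1$, and a smooth vector field $Z$ on $M$ with $d\theta(Z)=1$ and $dz(Z)=0$. The lifts to $\hM$ of metrics, bundles and foliations keep their names, and we also write $f$ for $\varphi^1$ on $\hM$.

For $\theta$ in a bounded interval, the metrics $m_\theta$ on $\tS$ are uniformly bi-Lipschitz to $m_0$. So they all have the same ideal circle $\partial\tS$. Let $\eta(x),\xi(x)\in\partial\tS$ be the backward and forward endpoints of the geodesic determined by $x\in\hM$, and put $\Theta=(\eta,\xi)$. These maps are $G$-equivariant, and they are continuous by (Q1).

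The flow $h^+_a$ preserves $\eta$. For each $\xi'\ne\eta(x)$ there is exactly one real number $r(x,\xi')$ with
$$
\xi\bigl(h^+_{r(x,\xi')}(x)\bigr)=\xi' .
$$
The function $r$ is $G$-invariant. It is continuous, by invariance of domain applied to $(x,a)\mapsto(x,\xi(h^+_ax))$. It vanishes exactly when $\xi'=\xi(x)$, and by \eqref{ecomm},
\begin{equation}\label{er}
r(\varphi^tx,\xi')=e^t\,r(x,\xi').
\end{equation}
For $a\ne0$ put
$$
Q_a(x)=\bigl(\eta(x),\,\xi(x),\,\xi(h^+_ax),\,p(x)\bigr).
$$
The group $\mathrm{PSL}_2(\R)$ acts simply transitively both on $T^1\HH^2$ and on ideal triples of a given cyclic order. Hence $Q_a$ is a continuous bijection onto $\mathcal T_a\times\R^{c-1}$, where $\mathcal T_a$ is the space of distinct triples in $\partial\tS$ with the cyclic order determined by the sign of $a$. By invariance of domain, $Q_a$ is a homeomorphism.

Finally, fix $\gamma\in\pi_1(S)$ with $\int_\gamma\omega\ne0$. Let $x_*\in p^{-1}(0)$ be tangent to the axis of $\gamma$, so that $\varphi^l(x_*)=\gamma x_*$ for some $l>0$. Put
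$$
(\eta_0,\xi_0)=\Theta(x_*),\qquad L=\Theta^{-1}(\eta_0,\xi_0).
$$

\subsection{Pseudo orbits that never separate}

\begin{proof}[Proof of Theorem B]
Lemma \ref{LPH} below gives partial hyperbolicity, part (1), and a continuous vector field $Z^c$ tangent to $E^c$ with $d\theta(Z^c)=1$. Lemma \ref{Lfol} gives part (2) and shows that $L$ is a center leaf. It remains to prove (3).

Let $a>0$ be small. Put $x_n=f^n(x_*)$ for $n\le0$. For $n\ge0$, obtain $x_{n+1}$ from $f(x_n)$ by following an integral curve of $Z^c$ for time $a$. This is a center $Ca$-pseudo orbit in $L$, and $\theta(x_n)=na$ for $n\ge0$.

By Lemma \ref{Lkey} below there is $\xi'\notin\{\eta_0,\xi_0\}$ such that the numbers $r_n=r(x_n,\xi')$ satisfy $|r_n|\le a$ for all $n\ge0$. By \eqref{er} the same bound holds for $n<0$. Put $y_n=h^+_{r_n}(x_n)$. Then for all $n\in\Z$,
$$
\Theta(y_n)=(\eta_0,\xi'),\qquad d(x_n,y_n)\le a,\qquad d(f(y_n),y_{n+1})\le Ca .
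$$
By Lemma \ref{Lfol}(c), $(y_n)$ is also a center $Ca$-pseudo orbit, with $C$ independent of $a$.

Project both sequences to $M$. Since $r_0\ne0$, we have $y_0\in\W^u_a(x_0)\setminus\{x_0\}$. By transversality, $y_0\notin\W^c_\rho(x_0)$. As $a$ is arbitrarily small, $f$ is not plaque expansive.
\end{proof}

\begin{lemma}\label{LPH}
There is a continuous vector field $Z^c=Z+\beta^+Y^++\beta^-Y^-$ on $M$ such that $f$ is partially hyperbolic with
$$
E^s=\R Y^-,\qquad E^c=\mathrm{span}\{X,Z^c,\partial_{z_1},\dots,\partial_{z_{c-2}}\},\qquad E^u=\R Y^+,
$$
and Theorem B(1) holds. Moreover, $E^{cs}$ is invariant under $\varphi^t$ and $h^-_a$, and $E^{cu}$ is invariant under $\varphi^t$ and $h^+_a$.
\end{lemma}

\begin{proof}
The derivative $Df$ preserves $X$ and each $\partial_{z_i}$, and it multiplies $Y^\pm$ by $e^{\pm1}$. Since $p\circ f=p$, there are smooth functions $\alpha^+,\alpha^-,\alpha^0$ on $M$ with
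$$
Df\,Z(x)=\bigl(Z+\alpha^+(x)Y^++\alpha^-(x)Y^-+\alpha^0(x)X\bigr)(f(x)).
$$
Put
$$
\beta^+=-\sum_{n\ge0}e^{-n-1}\,\alpha^+\circ f^n,\qquad \beta^-=\sum_{n\ge1}e^{-n+1}\,\alpha^-\circ f^{-n}.
$$
These functions are continuous and satisfy $\beta^\pm\circ f=\alpha^\pm+e^{\pm1}\beta^\pm$. Hence
$$
Df\,Z^c(x)=Z^c(f(x))+\alpha^0(x)X(f(x)).
$$
So $E^c$ is invariant, $\|Df^n|_{E^c}\|\le C(1+|n|)$, and $f$ is partially hyperbolic. It also follows that $\|Df^n\|\le Ce^{|n|}$. Therefore, with $t=d(x,y)$,
$$
|\beta^\pm(x)-\beta^\pm(y)|\le C\sum_{n\ge0}e^{-n}\min\{1,e^nt\}\le Ct(1+|\log t|).
$$

The bundle $E^{cs}$ consists of the vectors $w$ with $\|Df^nw\|=o(e^n)$ as $n\to+\infty$. This condition is preserved by $\varphi^t$, which commutes with $f$, and by $h_a^-$, since $f^n\circ h^-_a=h^-_{ae^{-n}}\circ f^n$. The case of $E^{cu}$ is symmetric.
\end{proof}

\begin{lemma}\label{Lfol}
The following hold on $\hM$.
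\begin{enumerate}
\item[{\rm(a)}] $\xi$ is constant on every $C^1$ curve tangent to $E^{cs}$, and $\eta$ is constant on every $C^1$ curve tangent to $E^{cu}$.
\item[{\rm(b)}] The level sets of $\xi$, $\eta$ and $\Theta$ are the leaves of foliations tangent to $E^{cs}$, $E^{cu}$ and $E^c$ respectively. These foliations are invariant under $f$ and $G$.
\item[{\rm(c)}] For every $D>0$ there is $C_D$ such that any $x,y$ with $\Theta(x)=\Theta(y)$ and $d(x,y)\le D$ are joined in their center leaf by a path of length at most $C_D\,d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\zeta:[0,1]\to\hM$ be tangent to $E^{cs}$, and fix $o\in\tS$. For $t\ge0$ the curve $\varphi^t\circ\zeta$ has length at most $C(1+t)$, and $\theta$ takes the same values on it as on $\zeta$. So its base curve has $m_0$-length at most $C(1+t)$ and stays outside the $m_0$-ball of radius $t/C-C$ about $o$, where $C$ depends on $\zeta$. The angle that the base curve subtends at $o$ is at most $C(1+t)/\sinh(t/C-C)$ for large $t$, and this tends to zero. Its ends converge to $\xi(\zeta(0))$ and $\xi(\zeta(1))$, so these points are equal. The case of $\eta$ is symmetric.

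(b) The homeomorphism $Q_1$ shows that the level sets form $C^0$ foliations, and their invariance is clear. By Peano's theorem there is an integral curve $\zeta:\R\to\hM$ of $Z^c$ through any given point. By (a), $\Theta$ is constant on it. Consider the map which sends $(t,s,z)$ to the translate of $\varphi^t(\zeta(s))$ by $z$. By Lemma \ref{LPH} it is an injective $C^1$ immersion tangent to $E^c$. Its image is a whole level set of $\Theta$, since each fiber contains exactly one orbit of $\varphi^t$ with given endpoints. Applying the flow $h^-_a$ to this level set parametrizes a level set of $\xi$, and by Lemma \ref{LPH} the parametrization is a $C^1$ immersion tangent to $E^{cs}$. For $\eta$ use $h^+_a$.

(c) Move from $x$ along $Z^c$ and the $z$ directions to a point $x'$ in the fiber of $y$. This takes length at most $Cd(x,y)$. Then $y=\varphi^t(x')$, where $|t|$ is the $m_{\theta(y)}$-distance between the two base points. On a region where $|\theta-\theta(y)|$ is bounded, the base point projection to $(\tS,m_{\theta(y)})$ has derivative bounded independently of $y$. Hence $|t|\le C_D\,d(x,y)$.
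\end{proof}

The next lemma is the main step. Along a true orbit, $r(\cdot,\xi')$ grows exponentially by \eqref{er}. Along a sequence in $L$ that drifts in $\theta$, it stays small for all time.

\begin{lemma}\label{Lkey}
Let $(x_n)_{n\ge0}$ be a sequence in $L$ such that $\sup_nd(x_n,x_{n+1})<\infty$ and $\sum_n\Lambda^{-\theta(x_n)}<\infty$. Then
$$
\lim_{\xi'\to\xi_0}\ \sup_{n\ge0}\,|r(x_n,\xi')|=0 .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{Lfol}(c), consecutive points $x_n$ are joined in $L$ by paths of bounded length. Let $\Gamma\subset L$ be the union of these paths, and let $U$ be the function of Sublemma \ref{SLU} below. By \eqref{eU} and the summability hypothesis, there is $K>0$ such that
\begin{equation}\label{eGamma}
\theta\ge-K\quad\text{and}\quad|U|\le K\qquad\text{on }\Gamma .
\end{equation}

Fix $a>0$. For $\xi'\notin\{\eta_0,\xi_0\}$ put
$$
N(\xi')=\{x\in L:\ |r(x,\xi')|=a\}.
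$$
The function $r(\cdot,\xi')$ does not vanish on the connected set $L$, so it has constant sign there. With this sign,
$$
N(\xi')=Q_{\pm a}^{-1}\bigl(\{(\eta_0,\xi_0,\xi')\}\times\R^{c-1}\bigr).
$$
Let $b(\xi')$ be the point of $N(\xi')$ with $p=0$.

In the coordinates $Q_a$, each element of $G$ is the product of a homeomorphism of $\mathcal T_a$ and a translation of $\R^{c-1}$. So translation of $\theta$ in these coordinates is a continuous flow on $\hM$ which commutes with $G$. Since $M$ is compact, this flow moves all points a uniformly bounded distance in times $|t|\le1$. The same is true for $Q_{-a}$. Every point of $N(\xi')$ is reached from $b(\xi')$ by one of these two flows followed by a translation of $z$, and the latter does not change $U$. Apply \eqref{eU} on successive unit time intervals and sum the geometric series. This gives a constant $K'$, \emph{independent of $\xi'$}, such that
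\begin{equation}\label{eN}
|U(x)-U(b(\xi'))|\le K'\qquad\text{for all }x\in N(\xi')\text{ with }\theta(x)\ge-K .
\end{equation}

By \eqref{er}, $b(\xi')=\varphi^t(x_*)$ with $t=\log(a/|r(x_*,\xi')|)$, and $t\to+\infty$ as $\xi'\to\xi_0$. Since
$$
U(\varphi^{t+l}x_*)=U(\varphi^tx_*)+\int_\gamma\omega,
$$
we get $|U(b(\xi'))|\to\infty$. So for $\xi'$ close to $\xi_0$, \eqref{eGamma} and \eqref{eN} show that $\Gamma$ does not meet $N(\xi')$. For $\xi'$ close to $\xi_0$ we also have $|r(x_0,\xi')|<a$. As $\Gamma$ is connected, $|r(\cdot,\xi')|<a$ on all of $\Gamma$.
\end{proof}

\begin{sublemma}\label{SLU}
There is a smooth function $U:\hM\to\R$, independent of $z$, such that $U(\gamma x)=U(x)+\int_\gamma\omega$ and, for every $D>0$, there is $C_D$ with
\begin{equation}\label{eU}
|U(x)-U(y)|\le C_D\,\Lambda^{-\theta(x)}\qquad\text{whenever }d(x,y)\le D .
\end{equation}
\end{sublemma}

\begin{proof}
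Let $\Psi(w,\theta)=(\psi(w),\theta-1)$ on $S\times\R$. There is a smooth function $u$ on $S\times\R$ with $u\circ\Psi+q=\Lambda u$. Indeed, take $u=0$ near $\theta=0$ and $u=q/\Lambda$ near $\theta=1$, interpolate, and extend by the equation. By \eqref{eomega}, the closed form $\Omega=\omega+du$ satisfies $\Psi^*\Omega=\Lambda\Omega$.

Let $U$ be the pullback to $\hM$ of a primitive of $\Omega$ on $\tS\times\R$. It has the required behavior under $\gamma$. The continuous function $\Lambda^{\theta}\|dU\|$ is $G$-invariant, hence bounded. Since $\|d\theta\|$ is also bounded, integrating $dU$ along a shortest path gives \eqref{eU}.
\end{proof}

\section{Failure of structural quasi-stability}\label{SPert}

We keep the notation of Section \ref{SEx}. A map $g$ close to $f$ has a unique lift $\hat g$ to $\hM$ close to $\varphi^1$, and a map $\pi$ close to $\id_M$ has a unique lift $\hat\pi$ close to the identity. These lifts commute with $G$. So $\theta\circ\hat g-\theta$ is a continuous function on $M$, and we say that $g$ has \emph{positive drift} if this function is everywhere positive. Recall that every $g$ that is $C^1$ close to $f$ is partially hyperbolic, and that its splitting tends uniformly to that of $f$ as $g\to f$ (see \cite{Pesin}).

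\begin{proof}[Proof of Theorem C]
Take $\ve_1$ and $\mathcal U$ from Lemma \ref{Lobs} below. By the continuity of $\Theta$ and the compactness of $M$, there is $\ve_2>0$ such that
\begin{equation}\label{eflip}
d(w,w')<\ve_2\quad\Longrightarrow\quad\xi(w')\ne\eta(w).
\end{equation}
Fix $\ve>0$ much smaller than $\ve_1$, $\ve_2$ and the injectivity radius of $M$, and take the corresponding $\alpha$ from Lemma \ref{Llabel} below. Shrink $\mathcal U$ to an open neighborhood of $f$ on which $d(f,g)<\ve$ and $\angle(E^c_g,E^c)<\alpha$. Let $\mathcal V$ be the set of $g\in\mathcal U$ with positive drift. It is $C^1$ open.

(1) Let $g\in\mathcal V$, and suppose that a continuous $\pi$ satisfies \eqref{eqs}. Lifting the short center paths in \eqref{eqs} gives $\Theta(\hat\pi\hat gx)=\Theta(f\hat\pi x)=\Theta(\hat\pi x)$. Hence $\hat\pi(\hat g^nx)\in\W^c(\hat\pi x)$ for all $n\ge0$. This point is within $\ve$ of $\hat g^nx$, which contradicts Lemma \ref{Lobs}.

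(2) Let $g\in\mathcal V$, and suppose that a foliation $\F$ is tangent to $E^c_g$. Each foliation $g^n\F$ is also tangent to $E^c_g$. Let $\pi_n$ be the map that Lemma \ref{Llabel} associates to it. Fix $x\in\hM$, let $F$ be the leaf of $\F$ through $x$, and put $w_n=\hat\pi_n(\hat g^nx)$.

Since $\hat g$ moves points a bounded distance, the leaves $\hat g^nF$ all have the same ideal set, in the sense defined before Lemma \ref{Llabel}. By that lemma, $\Theta(w_{n+1})$ and $\Theta(w_n)=\Theta(fw_n)$ agree as unordered pairs. As $d(fw_n,w_{n+1})\le C\ve<\ve_2$, \eqref{eflip} shows that they agree as ordered pairs. Thus $w_n\in\W^c(\hat\pi_0x)$ and $d(\hat g^nx,w_n)<\ve$ for all $n\ge0$. This contradicts Lemma \ref{Lobs} for the map $\pi_0$.

It remains to approximate $f$. The flow of $Z$ maps fibers to fibers, and all fibers in $M$ have the same Liouville volume by the Gauss--Bonnet theorem. So $\operatorname{div}Z$ has zero mean on each fiber. Solve $\Delta u=\operatorname{div}Z$ on each fiber, for the Sasaki metric and with $u$ of zero mean. The function $u$ is smooth on $M$. Subtracting its fiberwise gradient from $Z$ gives a smooth divergence free field $Z'$ with $d\theta(Z')=1$. Let $g_t$ be $f$ followed by the time $t$ map of $Z'$. Then $g_t$ preserves volume, $\theta\circ\hat g_t-\theta=t$, and $g_t\to f$ in the $C^\infty$ topology as $t\to0$. So $g_t\in\mathcal V$ for all small $t>0$.
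\end{proof}

\begin{lemma}\label{Lobs}
There are $\ve_1>0$ and a $C^1$ neighborhood $\mathcal U$ of $f$ with the following property. If $g\in\mathcal U$ has positive drift, then there is no continuous $\pi:M\to M$ such that $d(\pi,\id_M)<\ve_1$ and
\begin{equation}\label{eobs}
d\bigl(\hat g^nx,\W^c(\hat\pi x)\bigr)<\ve_1\qquad\text{for all }x\in\hM,\ n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The set
$$
\mathcal O=\{(w,w')\in\hM\times\hM:\ \xi(w')\ne\eta(w),\ |r(w,\xi(w'))|>1/2\}
$$
is open and $G$-invariant. It contains $\{(y,h^+_ay):y\in\hM,\ 1\le|a|\le3\}$, which is compact modulo $G$, and so it contains a uniform neighborhood of that set. As $g\to f$, arcs of length at most $3$ tangent to $E^u_g$ become uniformly close to orbit segments of $h^+_a$, by Gronwall's inequality. We can therefore choose a small $\ve_1$ and $\mathcal U$ such that for $g\in\mathcal U$:
\begin{enumerate}
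\item[(i)] $Dg$ expands $E^u_g$ by factors between $2$ and $3$;
\item[(ii)] if $y,y'$ are the ends of an unstable arc of $\hat g$ with length in $[1,3]$, and $d(w,y)<\ve_1$, $d(w',y')<\ve_1$, then $(w,w')\in\mathcal O$.
\end{enumerate}

Suppose that $g\in\mathcal U$ has positive drift and that $\pi$ exists. Being homotopic to the identity, $\pi$ is surjective, and so is $\hat\pi$. Choose $x$ with $\hat\pi x\in L$. By \eqref{eobs} there are points $w_n\in L$ with $d(w_n,\hat g^nx)<\ve_1$. The distances $d(w_n,w_{n+1})$ are bounded, and $\theta(w_n)$ grows at least linearly. By Lemma \ref{Lkey}, $\xi_0$ has a neighborhood $I$ such that
\begin{equation}\label{ehalf}
|r(w_n,\xi')|<1/2\qquad\text{for all }n\ge0,\ \xi'\in I .
\end{equation}

Since $\xi\circ\hat\pi$ is continuous, we can choose $x'\ne x$, joined to $x$ by an unstable arc of $\hat g$ of length less than $1$, such that $\xi'=\xi(\hat\pi x')\in I$. By (i), for some $n\ge0$ the image of this arc under $\hat g^n$ has length in $[1,3]$. By \eqref{eobs} there is $w'$ with $\xi(w')=\xi'$ and $d(w',\hat g^nx')<\ve_1$. Then (ii) gives $|r(w_n,\xi')|>1/2$, contrary to \eqref{ehalf}.
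\end{proof}

The \emph{ideal set} of a subset $F\subset\hM$ is the set of all limits in $\partial\tS$ of base points of sequences in $F$ along which $\theta$ is bounded. Two subsets at finite Hausdorff distance have the same ideal set. By (Q1), the ideal set of $\W^c(x)$ is $\{\eta(x),\xi(x)\}$.

\begin{lemma}\label{Llabel}
For every small $\ve>0$ there is $\alpha>0$ with the following property. Let $\F$ be a foliation of $M$ tangent to a continuous $c$-plane field $E$ with $\angle(E,E^c)<\alpha$. Then there is a continuous $\pi:M\to M$ with $d(\pi,\id_M)<\ve$ such that $\hat\pi$ maps each leaf $F$ of $\F$ in $\hM$ into a single center leaf, and this center leaf has the same ideal set as $F$.
\end{lemma}

\begin{proof}
For small $\alpha$, the field $E$ is transverse to the fibers of $p$. It meets their tangent spaces in a line field, spanned by a continuous vector field $X_E$ on $M$ with $\|X_E-X\|=O(\alpha)$. The restriction of $p$ to each leaf $F$ is a submersion. For $x\in F$, let $\ell_x:\R\to F$ be the level curve of $p|_F$ through $x$, parametrized with $\ell_x(0)=x$ and velocity $X_E$. Since $\F$ is a foliation, $\ell_x$ depends continuously on $x$, uniformly on compact time intervals.

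On time intervals of any fixed length, the curves $\ell_x$ become uniformly close to orbit segments of $\varphi^t$ as $\alpha\to0$. By (Q2), for small $\alpha$ the base curve of $\ell_x$ is a quasi-geodesic of $(\tS,m_{\theta(x)})$, with constants independent of $x$ and $\F$. Let $\Theta'(x)$ be its ordered pair of endpoints. By (Q1), $\Theta'$ is continuous.

Among the points $w$ in the fiber of $x$ with $\Theta(w)=\Theta'(x)$, let $\hat\pi(x)$ be the one whose base point is $m_{\theta(x)}$-nearest to that of $x$. The map $\hat\pi$ is continuous and commutes with $G$, so it descends to a map $\pi$ of $M$. To estimate $d(\hat\pi x,x)$, identify the fiber of $x$ with $T^1\HH^2$ so that $x$ becomes a fixed unit vector. As $\alpha\to0$, the base curves of $\ell_x$ converge on compact sets to the geodesic of that vector, uniformly in $x$ and $\F$. By (Q1) their endpoints converge as well. Hence $d(\pi,\id_M)<\ve$ if $\alpha$ is small.

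We claim that $\Theta'$ is constant on each leaf $F$. The field $E$ is uniformly continuous and uniformly transverse to the fibers. So there is $\rho'>0$ such that each $y\in F$ is the center of a box $B_y\subset F$ with uniformly bi-Lipschitz $C^1$ coordinates
$$
(t,\;p-p(y))\in(-\rho',\rho')\times(-\rho',\rho')^{c-1}.
$$
Given $x\in F$, put $y_k=\ell_x(ks)$ for $k\in\Z$, where $s>0$ is much smaller than $\rho'$. Let $x'$ be very close to $x$ in $F$. The set $\{p=p(x')\}$ meets $B_{y_k}$ in a single arc. The midpoint of the arc in $B_{y_{k+1}}$ is within leafwise distance $C(s+|p(x')-p(x)|)$ of $y_k$, so it lies in $B_{y_k}$. Thus consecutive arcs overlap, and all of them belong to $\ell_{x'}$. It follows that $\ell_x$ stays within bounded distance of $\ell_{x'}$, so $\Theta'(x)$ and $\Theta'(x')$ agree as unordered pairs. By the continuity of $\Theta'$ they agree as ordered pairs when $x'$ is close enough to $x$. Since $F$ is connected, the claim follows.

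Therefore $\hat\pi$ maps $F$ into the center leaf $\Theta^{-1}(\Theta'(x))$. As $F$ lies within $\ve$ of this leaf and contains $\ell_x$, its ideal set consists exactly of the two entries of $\Theta'(x)$.
\end{proof}

\end{document}
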